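\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[The critical density in the interacting KL-model]{The critical density for Bose--Einstein condensation in the interacting random Kac--Luttinger model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We locate the onset of Bose--Einstein condensation for bosons among Poissonian obstacles in dimension $d\ge3$ at fixed positive temperature. The particles repel each other through a potential $gw$, where $g$ is small but is held fixed in the thermodynamic limit. We prove that the critical density is $g^{-1}|\ln g|^{-d+o(1)}$. Below this density the one-particle density matrix decays exponentially. Above it, and up to any fixed multiple of $g^{-1}$, an extended state is macroscopically occupied. Both statements hold almost surely, for soft obstacles and for hard obstacles of small intensity. For soft obstacles we also find the exact threshold. Condensation sets in when the clearings with energy below the chemical potential percolate, two of them being joined if their distance is less than $|\ln g|/\alpha$, where $\alpha$ is the quenched Lyapunov exponent.
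\end{abstract}

\maketitle

\section{Introduction}

\noindent At which density does a Bose gas in a random medium begin to condense? For the ideal gas among Poisson distributed obstacles (the KL-model) this question goes back to Kac and Luttinger \cite{KL73,KL74}. The critical density is finite at every temperature, and above it the excess particles occupy the one-particle ground state. The latter statement was proved by Sznitman \cite{Szn23}, building on \cite{KPS20}. We answer the question for a gas with a weak repulsion that does not depend on the volume.

The condensate of the ideal gas sits in one clearing of logarithmic volume, so it is very sensitive to repulsion. Boccato, Kerner, Pechmann and Spitzer \cite{BKPS26} showed that, at zero temperature, it survives pair potentials with $\|w_N\|_1\ll N^{-1}(\ln N)^{-2/d}$, where $N$ is the particle number; see also \cite{BKP24}. They further showed that stronger interactions rule out condensation into any sufficiently localized state. A related result at positive temperature, for non-percolating vacancy sets, is in \cite{KP23}. The authors of \cite{BKPS26} ask whether some state is macroscopically occupied when the interaction is strong, and they note that their method leaves extended states open. In one dimension, condensation is known in a mean-field limit \cite{SYZ12} and its absence is known for impenetrable particles \cite{SW16}. Without disorder, proofs of condensation for a fixed interaction have recently been announced \cite{OAI26a,OAI26b}; we do not use them. None of these works locates the transition between the localized and the condensed phase, which is the central object of the physical theory \cite{FWGF89,FNP09}.

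We take the thermodynamic limit at fixed temperature and fixed pair potential $gw$, in dimension $d\ge3$. Theorem~\ref{ThmDensity} shows that for small $g$ the transition takes place at the density
\[
 \rho_c=\frac1{g\,|\ln g|^{d+o(1)}}\ .
\]
Below this density no state contains more than $O((\ln L)^d)$ particles in a box of side $L$. Above it the constant function is macroscopically occupied. For soft obstacles Theorem~\ref{ThmExact} is much more precise. It identifies the critical chemical potential $\mu_c$ through
\[
 \PP\Big(\text{the one-particle ground state energy in a cube of side }\tfrac{|\ln g|}{\alpha}\text{ exceeds }\mu_c\Big)\longrightarrow e^{-n_c}\qquad(g\to0)\ .
\]
Here $\alpha$ is Sznitman's quenched Lyapunov exponent and $n_c$ is the critical intensity of continuum percolation.

The mechanism is as follows. Each clearing with energy below $\mu$ fills with $g^{-1+o(1)}$ particles. Two such clearings at distance $D$ are coupled by tunnelling, with an energy of roughly $g^{-1}e^{-\alpha D}$, so their phases lock when $\alpha D<|\ln g|$. Reducing exponentially spread couplings to a percolation problem is a classical heuristic \cite{AHL71,KSS73}; for bosonic puddles see \cite{FNP09}. Our task is to derive it from the many-body Hamiltonian. For the condensed phase we extract from the Feynman--Kac measure an integer current whose conditional law is exactly Gaussian. We then use a second moment argument over unpredictable paths. Such paths were introduced in \cite{BPP98,HM98} and applied to classical spin systems in \cite{AMMSS18,GS22}; see also \cite{DG23} for spins in a random environment.

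Sections~\ref{SecModel} and~\ref{SecPrelim} contain the model and the results that we quote. Section~\ref{SecAux} provides a priori bounds. In Sections~\ref{SecAbs} and~\ref{SecEx} we prove criteria for absence and for existence of condensation that involve only the one-particle operator. We verify them in Sections~\ref{SecMainI} and~\ref{SecMainII}, and we discuss the results and their limits in Section~\ref{SecFinal}.

\section{The interacting random Kac--Luttinger model}\label{SecModel}

\noindent Let $d\ge3$ and let $\{x_m^\omega\}$ be a Poisson process on $\R^d$ with intensity $\nu>0$ and law $\PP$. For $r>0$ and $V_0\in(0,\infty]$ put
\[
 V=V_0\sum_m1_{\{|\cdot-x_m^\omega|\le r\}}\ ,\qquad h=-\Delta+V\ .
\]
The obstacles are \emph{soft} if $V_0<\infty$. They are \emph{hard} if $V_0=\infty$, which means Dirichlet conditions on them. For open $O\subset\R^d$, let $h_O$ be the Dirichlet restriction of $h$ to $O$ and let $E(O)$ be the bottom of its spectrum. We write $B_R(x)$ for an open ball and $\Lambda=\Lambda_L=(-L/2,L/2)^d$. A \emph{unit cube} is a cube of side one centered at a point of $\Z^d$.

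The pair potential $w\ge0$ is bounded and even, vanishes outside some ball $B_{r_w}(0)$, and is bounded below by a positive constant near the origin. On the bosonic Fock space, with number operator $N$, consider
\[
 H=\dG(h_\Lambda)+g\sum_{i<j}w(x_i-x_j)\ ,\qquad Z=\tr e^{-\beta(H-\mu N)}\ ,
\]
where $0<g<1$, $0<\beta<\infty$ and $\mu\in\R$. Let $\gamma$ be the one-particle density matrix of the Gibbs state, normalized so that $\tr\gamma$ is the mean particle number. The density $\rho_L(\mu)=\tr\gamma/|\Lambda|$ increases continuously from $0$ to $\infty$. As for the ideal gas, prescribing a density $\rho$ means choosing $\mu=\mu(L,\omega)$ with $\rho_L(\mu)=\rho$.

\begin{definition}\label{DefPhases}
Fix $g$ and a set of chemical potentials (or of densities). The gas is \emph{localized} on this set if there is $C_g<\infty$ such that $\PP$-almost surely, for all large $L$ and uniformly on the set,
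\[
 \|\gamma\|\le C_g(\ln L)^d\qquad\text{and}\qquad\langle1_I,\gamma1_J\rangle\le C_g\,e^{-\dist(I,J)/C_g}
\]
for all unit cubes $I,J$ with $\dist(I,J)\ge C_g\ln L$. It is \emph{condensed} if there is $c_g>0$ such that, in the same sense,
\[
 \langle\varphi,\gamma\varphi\rangle\ge c_g|\Lambda|\qquad\text{for }\varphi=|\Lambda|^{-1/2}1_\Lambda\ .
\]
\end{definition}

Throughout, $d,\beta,\nu,r,V_0,w$ are fixed, and
\[
 \ell=\ln(1/g)\ ,\qquad\ell_1=\lceil\ln\ell\rceil\ .
\]
Constants $c,C$ may depend on the fixed data and on parameters fixed in the statement being proved, but not on $g$, $L$ or $\omega$. The symbol $o(1)$ and the phrase ``with high probability'' refer to $g\to0$. We ignore the rounding of large lengths to integers.

\section{Preliminaries}\label{SecPrelim}

\subsection{The Feynman--Kac representation}
We use the representation of \cite{Gin71}. A \emph{leg} is a continuous path $X:[0,\beta]\to\Lambda$. Legs from $x$ to $y$ carry the unnormalized Brownian bridge measure (generator $\Delta$) multiplied by $\exp(\beta\mu-\int_0^\beta V(X_t)\,dt)$. Their total mass is $e^{-\beta(h_\Lambda-\mu)}(x,y)$. A \emph{chain} is a sequence of legs, each starting where the previous one ends. Its intermediate points are integrated with Lebesgue measure.

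A configuration consists of a finite set of points, with measure $dx_1\cdots dx_n/n!$, a permutation of these points, and a leg from each point to its image. It has the additional weight
\[
 \exp\Big(-\sum_{\{X,Y\}}U(X,Y)\Big)\ ,\qquad U(X,Y)=g\int_0^\beta w(X_t-Y_t)\,dt\ ,
\]
where the sum runs over pairs of distinct legs. The total weight is $Z$. We write $\mathbf P$ and $\langle\cdot\rangle$ for the normalized measure and its expectation.

Let $\gamma^{(k)}\ge0$ be the $k$-particle density matrix. Then $Z\gamma^{(k)}(x_1,\dots,x_k;y_1,\dots,y_k)$ is the weight of the configurations that contain in addition $k$ open chains, each with at least one leg, leading from the $x_i$ to the $y_j$ in any order. The diagonal of $\gamma^{(k)}$ is the $k$-th factorial moment density of the points. The kernel of $\gamma=\gamma^{(1)}$ is symmetric and non-negative.

\subsection{Poissonian obstacles}
Let $\lambda_d$ be the lowest Dirichlet eigenvalue of $-\Delta$ on the unit ball $B_1$, and let $c_0=\lambda_d(\nu|B_1|/d)^{2/d}$. For soft and for hard obstacles \cite[Chapter~4, Theorem~4.6]{Szn98},
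\begin{equation}\label{Lifshitz}
 \lim_{L\to\infty}(\ln L)^{2/d}E(\Lambda_L)=c_0\qquad\PP\text{-almost surely.}
\end{equation}
For $\theta>0$ we put
\[
 \mu_\theta=c_0(\theta\ln\ell)^{-2/d}\ .
\]
If $\lambda_dR^{-2}=\mu_\theta$, then a given ball of radius $(1+o(1))R$ is free of obstacles with probability $\ell^{-d\theta+o(1)}$.

For soft obstacles and $s\ge0$, let $\tau_y$ be the time at which Brownian motion hits $\overline{B_1(y)}$, and define
\begin{align*}
 q_s(x,y)&=\mathrm E_x\Big[e^{-\int_0^{\tau_y}(s+V(X_t))\,dt};\ \tau_y<\infty\Big]\ ,\\
 D_s(x,y)&=\max\Big\{-\inf_{B_1(x)}\ln q_s(\cdot,y),\,-\inf_{B_1(y)}\ln q_s(\cdot,x)\Big\}\ .
\end{align*}
We quote the following facts from \cite[Chapter~5, Section~2]{Szn98}. The function $D_s$ satisfies the triangle inequality. It differs from $-\ln q_s(x,y)$ by at most $C(1+\sup V)$, with the supremum taken over a bounded neighborhood of $\{x,y\}$. Almost surely $D_s(0,x)/|x|\to\alpha_s$ as $|x|\to\infty$, and
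\[
 \alpha_s\downarrow\alpha:=\alpha_0>0\qquad(s\downarrow0)\ .
\]
The limit does not depend on the direction because the law of $V$ is rotation invariant. Apply this shape theorem at each point of a fine net, on the scale $\ell$, and use the triangle inequality. This shows that, for fixed $A$ and $s$,
\begin{equation}\label{Shape}
 \ell^{-1}\sup_{x,y\in\Lambda_{A\ell}}\big|D_s(x,y)-\alpha_s|x-y|\big|\longrightarrow0\qquad\text{in probability.}
\end{equation}
For soft obstacles we also have $V\le\ell_1$ on $\Lambda_{\ell^3}$ with high probability.

\subsection{Percolation}
Join two points of a Poisson process of intensity $n$ if their distance is at most one, and let $n_c\in(0,\infty)$ be the critical intensity for an infinite component. Restrict the graph to a cube of side $A$ and call a component \emph{large} if its diameter is at least $A/10$. The following holds with probability tending to one as $A\to\infty$; see \cite[Chapter~10]{Pen03} and \cite{PP96}.
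\begin{enumerate}[(P1)]
\item If $n<n_c$, there is no large component.
\item If $n>n_c$, there is exactly one large component, and it comes within distance one of every face of the cube.
\end{enumerate}

A random set $\cB\subset\Z^d$ is \emph{$p$-sparse} if each finite set $A$ is contained in $\cB$ with probability at most $p^{|A|}$. If this is known only for sets $A$ whose points are a fixed distance apart, then $\cB$ is $p^c$-sparse. A union of boundedly many $p$-sparse sets, and a bounded neighborhood of a $p$-sparse set, are $Cp^c$-sparse. These statements follow by passing to a subset of $A$ of proportional size.

A \emph{cluster} of $\cB$ is a component for $*$-adjacency, $|z-z'|_\infty=1$. The exterior $*$-boundary of a finite cluster is connected by nearest-neighbor steps \cite{Tim13}. So if no cluster contains or encloses an endpoint of a nearest-neighbor path, the path can be \emph{rerouted} along the boundaries of the clusters that it meets, and it then avoids $\cB$.

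For a length $b$, the \emph{block} $z\in\Z^d$ is the cube of side $b$ centered at $bz$, and $Q_z$ is the concentric open cube of side $3b$. An event attached to $z$ is \emph{local} if it depends only on the Poisson points in the concentric cube of side $9b$. We let $p_0>0$ be a sufficiently small constant that depends only on $d$.

\section{Auxiliary results}\label{SecAux}

\noindent In this section $\mu\le M$ for a fixed $M$, and $\mu_+=\max\{\mu,0\}$. For bounded $f$ let $Z(f)=\tr e^{-\beta(H-\mu N-\dG(f))}$ and
\[
 \Phi(f)=\ln\frac{Z(f)}Z=\ln\Big\langle\exp\sum_X\int_0^\beta f(X_t)\,dt\Big\rangle\ .
\]
The functional $\Phi$ is convex and increasing, and $\Phi(0)=0$. A \emph{step function} is a function that is constant on unit cubes. The first lemma bounds local particle numbers from both sides. Parts (i) and (ii) use localization in Fock space, see for example \cite{Lew11}.

\begin{lemma}\label{LemAverage}
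\begin{enumerate}[$(\mathrm i)$]
\item If $0\le f\le1$ is a step function, then $\Phi(f)\le Cg^{-1}\int f$.
\item There is $c_1>0$ such that, for every integer $s\ge d$ and every union $A$ of unit cubes with mutual distances at least $10ds$,
\[
 \Phi(c_11_A)\le Cg^{-1}|A|\big(s^{-1}+s^d(g+\mu_+^2)\big)\ .
\]
\item Let $R\ge r_w$ and $0<t\le\eta$. Let $A$ be a set of points with mutual distances at least $10R$, such that $B_R(v)\subset\Lambda$ and $E(B_R(v))\le\mu-\eta$ for $v\in A$. Then
\[
 \Phi\Big(-t\sum_{v\in A}1_{B_{R+r_w}(v)}\Big)\le-c\,g^{-1}t\eta|A|\ .
\]
In particular, each ball $B_{R+r_w}(v)$ contains at least $c\eta/g$ particles on average.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\vartheta:\R^d\to[0,\pi/2]$ be Lipschitz and vanish outside a union $D$ of unit cubes. Let $Z_D$ denote the partition function in $D\cap\Lambda$. We claim that
\begin{equation}\label{Loc}
 Z(f)\le Z_D(f_1)Z(f_2)\qquad\text{if}\quad f+|\nabla\vartheta|^2\le f_1\sin^2\vartheta+f_2\cos^2\vartheta\ .
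\end{equation}
The map $\varphi\mapsto(\varphi\sin\vartheta,\varphi\cos\vartheta)$ lifts to an isometry from Fock space into a tensor product of two Fock spaces. Pull back the sum of the two Hamiltonians that define the right side of \eqref{Loc}. By the IMS formula and $w\ge0$, the result is at most $H-\mu N-\dG(f)$. The min-max principle gives \eqref{Loc}.

The interaction is at least $cg\sum_QN_Q(N_Q-1)$, where $N_Q$ counts the particles in the cubes $Q$ of a sufficiently fine fixed grid. The logarithm of the partition function of the free Dirichlet gas in $D$ at chemical potential zero is at most $C|D|$. Completing the square in $N_Q$, we obtain, for fixed $\kappa<1$ and all $a\ge0$,
\begin{equation}\label{Stab}
 \ln Z_D(f_1)\le Cg^{-1}|D|(g+\mu_+^2+a^2)\qquad\text{if }f_1\le a-\kappa\Delta\text{ as forms on }H_0^1(D)\ .
\end{equation}

(i) Let $A$ be a union of cubes from a grid of integer mesh $s$, and let $A^+$ be its union with all adjacent grid cubes. Choose $\vartheta=\pi/2$ on $A$ and $\vartheta=0$ outside $A^+$, with $|\nabla\vartheta|^2\le C_1s^{-2}$ and $C_1\ge1$. Apply \eqref{Loc} and \eqref{Stab} with $f_1=3C_1s^{-2}$ and $f_2=C_1s^{-2}1_{A^+}$. By convexity,
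\[
 \Phi(2C_1s^{-2}1_A)\le Cg^{-1}|A^+|(g+\mu_+^2+s^{-4})+\tfrac12\Phi(2C_1s^{-2}1_{A^+})\ .
\]
We iterate this inequality. After $j$ enlargements the volume is at most $(2j+1)^d|A|$. The remainder tends to zero since $\Lambda$ is bounded. Hence
\begin{equation}\label{Coarse}
 \Phi(2C_1s^{-2}1_A)\le Cg^{-1}|A|(g+\mu_+^2+s^{-4})\ .
\end{equation}
Take $s=1$, write $f=\int_0^11_{\{f>t\}}\,dt$ and use convexity again.

(ii) Let $p=(d-3)/2$ and $p^2<q<(d-2)^2/4$. In coordinates centered at each cube of $A$ put
\[
 \vartheta=a_0(1+|x|^2)^{-p/2}\chi(|x|/s)\ ,\qquad f_1=\frac q{1+|x|^2}\ ,\qquad f_2=s^{1-d}1_{\{|x|\le2s\}}\ .
\]
Here $\chi$ is a fixed cutoff, equal to one on $[0,1]$ and to zero on $[2,\infty)$. Choose the constant $a_0>0$ small. Then $f_1\sin^2\vartheta-|\nabla\vartheta|^2$ is non-negative for $|x|\le s$, and it is at least some $c_1>0$ on the central cube. For $|x|\ge s$ we have $|\nabla\vartheta|^2\le f_2\cos^2\vartheta$. So \eqref{Loc} applies to $f=c_11_A$. By Hardy's inequality, \eqref{Stab} holds with $a=0$ and $|D|\le Cs^d|A|$. By convexity and \eqref{Coarse},
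\[
 \Phi(f_2)\le s^{3-d}\cdot Cg^{-1}s^d|A|(g+\mu_+^2+s^{-4})\ .
\]
Adding the two bounds proves (ii).

(iii) Let $f=t\sum_v1_{B_{R+r_w}(v)}$ and let $\varphi_v\ge0$ be a normalized ground state in $B_R(v)$. Take the Gibbs state of $H-\mu N+\dG(f)$ and conjugate it with the Weyl operator of $\zeta\sum_v\varphi_v$, where $2g\|w\|_\infty\zeta^2=t$. The entropy does not change. Terms that do not conserve the particle number have expectation zero, and the exchange term is at most the direct term because $w\ge0$. Thus the new expectation of $H-\mu N$ is at most the old expectation of $H-\mu N+\dG(f)$ plus
\[
 |A|\big(-\eta\zeta^2+\tfrac12g\|w\|_\infty\zeta^4\big)\le-\tfrac34\eta\zeta^2|A|\ .
\]
The Gibbs variational principle gives the bound. The last statement follows from Jensen's inequality.
\end{proof}

Next we pass from time averages to a fixed time.

\begin{lemma}\label{LemFixed}
For bounded Lipschitz $f$,
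\[
 \ln\Big\langle\exp\sum_Xf(X_0)\Big\rangle\le\Phi\big(f/\beta+|\nabla f|^2/4\big)\ .
\]
Consequently there is $c_2\in(0,1)$ such that the left side is at most $Cg^{-1}\int f$ for all step functions $0\le f\le c_2$.
\end{lemma}

\begin{proof}
We use Davies' method \cite{Dav89} at fixed particle number. Let $F=\dG(f)$ and $H'=H-\dG(f/\beta+|\nabla f|^2/4)$. For $\psi_t=e^{(t/\beta-1/2)F}e^{-tH}e^{F/2}\psi$ and $0<t<\beta$ one has
\[
 \tfrac12\tfrac d{dt}\|\psi_t\|^2\le-\langle\psi_t,H'\psi_t\rangle\ .
\]
The same computation applies on the $k$-th exterior power of the Hilbert space. It shows that the product of the $k$ largest eigenvalues of $e^{F/2}e^{-\beta H}e^{F/2}$ is at most the corresponding product for $e^{-\beta H'}$. This weak log-majorization implies $\tr e^Fe^{-\beta H}\le\tr e^{-\beta H'}$, which is the first claim.

A step function with values $f_I$ is bounded by $\sum_If_I\chi_I$, where the $\chi_I\ge1_I$ are translates of a fixed bump function. The second claim now follows from Lemma~\ref{LemAverage}(i).
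\end{proof}

Let $t(x,y)\ge0$ be a kernel. Allow each step of the permutation to be either a leg or a \emph{jump}, which has weight $t(x,y)$ and interacts with nothing. Let $Z_t$ be the resulting total weight. Put $t_{IJ}=\sup_{I\times J}t$ for unit cubes $I,J$, and $[t]=\sum_{I,J}t_{IJ}$.

\begin{lemma}\label{LemJump}
If all row and column sums of $(t_{IJ})$ are at most $c_2/4$, then $\ln(Z_t/Z)\le Cg^{-1}[t]$.
\end{lemma}

\begin{proof}
Cycles that consist of jumps only contribute the factor $\exp(\sum_kk^{-1}\int t^k(x,x)\,dx)\le e^{2[t]}$. In the other cycles, a maximal run of jumps has the kernel $\hat t=\sum_{k\ge1}t^k$, and removing these runs leaves open chains. Therefore
\[
 \frac{Z_t}Z\le e^{2[t]}\sum_{k\ge0}\frac1{k!}\tr\big(\hat t^{\otimes k}\gamma^{(k)}\big)\ .
\]
Let $f$ be the step function with values $f_I=2\sum_J(t_{IJ}+t_{JI})$. It dominates both marginals of $\hat t$. By the Schur test, $\hat t=\sqrt f\,S\sqrt f$ with $\|S\|\le1$. Since $\gamma^{(k)}$ is a positive operator, the sum is at most
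\[
 \sum_k\frac1{k!}\tr\big(f^{\otimes k}\gamma^{(k)}\big)=\Big\langle\prod_X\big(1+f(X_0)\big)\Big\rangle\ .
\]
Now apply Lemma~\ref{LemFixed}, with $\int f=4[t]$.
\end{proof}

We use this lemma as follows. If we distinguish some chains without common legs and drop all their interactions, the weight increases and each of these chains becomes a jump.

The last lemma of this section concerns one particle. Call $x\in\Z^d$ \emph{$\theta$-deep} if $E(B_{\ell_1}(x))\le\mu_\theta$. A \emph{tile} is a cube of a fixed grid of mesh $\ell_1$, made of unit cubes. Let $\cD_\theta$ be the union of the tiles within distance $2\ell_1$ of a $\theta$-deep point.

\begin{lemma}\label{LemOne}
Fix $\theta,\kappa>0$.
\begin{enumerate}[$(\mathrm i)$]
\item A given point is $\theta$-deep with probability at most $\ell^{-d\theta+o(1)}$.
\item If $O$ meets no ball $B_{\ell_1}(x)$ with $\theta$-deep $x$, then $E(O)\ge(1-o(1))\mu_\theta$. Moreover, $\|1_Fe^{-\beta h}1_F\|\le e^{-(1-o(1))\beta\mu_\theta}$ for $F=\R^d\setminus\cD_\theta$.
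\item Let $P=e^{-\beta h_O}$ and $0<\mu\le1$. If a set $F$ satisfies $\|1_FP1_F\|\le e^{-(1+\kappa)\beta\mu}$, then
\[
 \sum_{k\ge1}e^{k\beta\mu}\big[P(1_FP)^{k-1}\big](x,y)\le C\mu^{-1}e^{-c\sqrt\mu\,|x-y|}\ .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\theta'<\theta$. By \eqref{Lifshitz}, a cube of side $\ell^{\theta'}$ has energy above $\mu_\theta$ with high probability. It contains $\ell^{d\theta'-o(1)}$ balls of radius $\ell_1$ with independent energies. So the probability in question is at most $\ell^{-d\theta'+o(1)}$.

(ii) The first claim is the IMS formula on the scale $\ell_1$, whose error is $C\ell_1^{-2}=o(\mu_\theta)$. For the second claim, split the Brownian paths starting in $F$ according to whether they reach one of the balls. Those that do contribute an operator of norm at most $Ce^{-c\ell_1^2}=o(\mu_\theta)$.

(iii) The $k$-th term is at most $Ce^{-k\beta\kappa\mu}$, and also at most $C\exp(k\beta\mu-|x-y|^2/(4k\beta))$. A weighted geometric mean of these bounds is at most $C\exp(-ck\mu-c|x-y|^2/k)$. Summing over $k$ gives the claim.
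\end{proof}

\section{A criterion for absence of BEC}\label{SecAbs}

\noindent Let $G^O_\mu=\sum_{k\ge1}e^{-k\beta(h_O-\mu)}$. Given $\mu_*$ and $\eps>0$, call the block $z$ \emph{insulating} if there are an open set $O\subset Q_z$ and a length $a>0$ with the following properties.
\begin{enumerate}[(a)]
\item Every continuous path between the block and $\partial Q_z$ has a piece inside $O$ whose endpoints are at least $a+2\ell^{2/3}$ apart.
\item $G^O_{\mu_*}(x,y)\le g^{1+\eps}$ whenever $|x-y|\ge a$.
\end{enumerate}

\begin{proposition}\label{PropAbs}
Fix $\eps,M>0$ and let $g$ be small. Suppose that $\ell\le b\le\ell^2$, that $\mu_*\le M$, and that each block is insulating with probability at least $1-p_0$. Then the gas is localized for $\mu\le\mu_*$.
\end{proposition}

\begin{proof}
Being insulating is a local event. Path counting and the Borel--Cantelli lemma therefore give the following, almost surely for large $L$. Every self-avoiding $*$-path of $n\ge C\ln L$ blocks that starts in $\Lambda$ contains a set $A$ of at least $cn$ insulating blocks whose cubes $Q_z$ are at least $b$ apart.

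Let $n=\lfloor\dist(I,J)/(2db)\rfloor\ge C\ln L$. An open chain from $I$ to $J$ visits all blocks of some self-avoiding $*$-path of length $n$ starting at $I$. There are at most $C^n$ such paths. Fix one, together with its set $A$, and let $W$ be the weight of the corresponding configurations divided by $Z$.

Call a leg \emph{long} if its diameter is at least $\ell^{2/3}$. Let $z\in A$. By (a), either a long leg meets $Q_z$, or the open chain has a subchain in the set $O$ of that block, without long legs, whose endpoints are at least $a$ apart. Distinguish one such leg or subchain for each $z\in A$. Put $\kappa=g^{-\eps/2}$. Give each distinguished subchain the factor $\kappa$, and give a distinguished long leg the factor $\kappa^j$ if it meets $j$ of the cubes $Q_z$, $z\in A$. The product of these factors is at least $\kappa^{|A|}$. Turn the distinguished objects into jumps, and close the open chain by a jump of weight $g1_{J\times I}$. This gives
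\[
 g\kappa^{|A|}W\le Z_t/Z\ ,
\]
where $t$ is the sum of the three kinds of jump kernels.

By (b), the subchains contribute at most $Cb^{2d}\kappa g^{1+\eps}\le g$ per block to $[t]$. By the Gaussian estimates for Brownian bridges, the long legs from $x$ to $y$ that meet $j\ge1$ of the cubes have mass at most
\[
 C\exp\Big(-cj\ell^{4/3}-c|x-y|^2-c\dist\big(x,\textstyle\bigcup_{z\in A}Q_z\big)^2\Big)\ .
\]
Since $\kappa^j=e^{\eps j\ell/2}$, they also contribute at most $g|A|$. Thus $[t]\le3g|A|$, and all row and column sums are at most $3g$. Lemma~\ref{LemJump} yields $W\le g^{-1}(C/\kappa)^{|A|}$. Summing over the $*$-paths, we get $\langle1_I,\gamma1_J\rangle\le g^{-1}e^{-n}$ for small $g$.

By Lemma~\ref{LemAverage}(i), a unit cube contains at most $C/g$ particles on average, so $\langle1_I,\gamma1_J\rangle\le C/g$ for all $I,J$. Hence the matrix $(\langle1_I,\gamma1_J\rangle)_{I,J}$ has norm at most $C_g(\ln L)^d$. Let $P=e^{\beta(M+\Delta)}$. Dropping the interactions of the first and the last leg of the open chain gives $\gamma\le P+P^2+P\gamma P$ as kernels. Since $\sum_I\sup_I(P|\varphi|)^2\le C\|\varphi\|_2^2$, the bound on $\|\gamma\|$ follows.
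\end{proof}

\section{A criterion for existence of BEC}\label{SecEx}

\noindent We first construct random paths that avoid a sparse set and rarely meet. The multiscale construction is a variant of those in \cite{BPP98,HM98}. A \emph{contact} of two paths $\pi,\pi'$ in $\Z^d$ is a pair $z\in\pi$, $z'\in\pi'$ with $|z-z'|_\infty\le3$.

\begin{lemma}\label{LemPaths}
There are $p_1,c_3,C>0$ depending only on $d$, and numbers $c_{xy}(A)\ge0$ for $x\ne y\in\Z^d$ and finite $A\subset\Z^d$, with the following properties.
\begin{enumerate}[$(\mathrm i)$]
\item $\sum_Ac_{xy}(A)p_1^{|A|}\le1/100$. For $s\ge1$, the sets $A\not\subset B_s(x)\cup B_s(y)$ contribute at most $Cs^{-1/8}$ to this sum.
\item Let $\cB$ be finite with $\sum_{A\subset\cB}c_{xy}(A)<1$. Then there is a random nearest-neighbor path from $x$ to $y$ in $B_{C|x-y|}(x)\setminus\cB$ such that two independent copies satisfy $\mathrm E\exp(c_3\,\#\{\text{contacts}\})\le3$.
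\end{enumerate}
\end{lemma}

\begin{proof}
Let $D=|x-y|$ and $\tau(t)=(1-|t|)_+$. Let $U_{kj}$ be independent and uniform in the unit ball of $(y-x)^\perp$. Put
\[
 \zeta(t)=\frac1{10}\sum_{k\ge1}\frac{2^k}{k^2}\sum_jU_{kj}\,\tau(2^{-k}t-j)\ ,
\]
keeping only the terms supported in $[0,D]$. This function is $1$-Lipschitz. Let $\pi_0$ be a lattice path from $x$ to $y$ within bounded distance of the curve $x+t(y-x)/D+\zeta(t)$. For two independent copies,
\[
 \sum_{z\in\pi_0,\,z'\in\pi_0'}e^{-|z-z'|}\le CJ\ ,\qquad J=\sum_{t=0}^{\lfloor D\rfloor}J_t\ ,\quad J_t=e^{-|\zeta(t)-\zeta'(t)|/3}\ .
\]
Condition on all terms whose support begins before $t$. Let $t'>t$ and $m=\min\{t'-t,D-t'\}$. If $m\ge8$, some unconditioned term with $2^k\ge m/4$ has $\tau(2^{-k}t'-j)\ge1/2$. The conditional expectation of $J_{t'}$ is then at most $C(m^{-1}\ln^2m)^{d-1}\le Cm^{-3/2}$, because $d\ge3$. This is summable in $t'$. Hence $\mathrm EJ^k\le k!\,C^k$, and $\mathrm Ee^{4a J}\le2$ for some $a>0$. Moreover, $J^{(s)}=\sum_{s\le t\le D-s}J_t$ has mean at most $Cs^{-1/2}$.

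The \emph{lumps} of a set are its components with respect to steps of length at most $10d$. Let $\mathcal A$ be the family of non-empty finite sets all of whose lumps come within distance $10d$ of both $\pi_0$ and $\pi_0'$. Define
\[
 c_{xy}(A)=e^{|A|}\,\mathrm E\big[e^{aJ};A\in\mathcal A\big]+1\big\{A\ne\emptyset\text{ is $*$-connected},\ \dist(A,\{x,y\})\le|A|\big\}\ .
\]
There are at most $C^m$ lumps of size $m$ near a given point, and a lump near both $z$ and $z'$ has size at least $c|z-z'|$. So for small $p$,
\[
 \sum_{A\in\mathcal A}(ep)^{|A|}\le e^{C\sqrt p\,J}-1\ .
\]
This proves the first bound in (i). If $A\in\mathcal A$ is not contained in $B_s(x)\cup B_s(y)$, one of its lumps has size at least $cs$ or stays at distance $s/2$ from $x$ and $y$. These sets contribute at most $C\,\mathrm E[e^{2aJ}(J^{(cs)}+e^{-cs}J)]$, which is at most $Cs^{-1/8}$ by H\"older's inequality. The second term in $c_{xy}$ has an exponential tail.

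Under the hypothesis of (ii), every cluster of $\cB$ has fewer points than its distance from $\{x,y\}$. So $\pi_0$ can be rerouted, and it stays in $B_{CD}(x)$. Two rerouted paths have at most $C(J+|A|)$ contacts, where $A$ is the union of the lumps of $\cB$ that come within $10d$ of both $\pi_0$ and $\pi_0'$. This set is empty or belongs to $\mathcal A$. For small $c_3$ the expectation in (ii) is therefore at most $\mathrm Ee^{aJ}+\sum_{A\subset\cB}c_{xy}(A)\le3$.
\end{proof}

Let $R,T,\mu_*,\eps$ be given and put $\eta=R^{-20d^2}$. A \emph{hub} is a point $v$ such that
\[
 E(B_R(v))\le\mu_*-\eta\qquad\text{and}\qquad V\le\ell_1\ \text{ on }B_{R+3\sqrt R}(v)\ .
\]
The \emph{size} of a chain is the sum, over its legs, of the number of unit cubes visited by the leg. For hubs $u,v\in Q_z$, consider the chains from $B_1(u)$ to $B_2(v)$ that have size at most $T$ and stay within distance $b$ of $Q_z$. We call $u$ and $v$ \emph{coupled} if these chains have total mass at least $g^{1-10\eps}$, and the same holds with $u,v$ exchanged. The mass is computed at $\mu=0$ in $\R^d$, with both endpoints integrated.

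\begin{proposition}\label{PropEx}
Fix $0<\eps<1/20$ and $K,M>0$. Let $R,b,T,\mu_*,\mu^*$ depend on $g$, with
\[
 R\to\infty\ ,\qquad R\le\ell^{1/(4d)}\ ,\qquad\ell^{1/2}\le b\le\ell^2\ .
\]
Assume either that $T\le K\ell$ and $\mu^*\to0$, or that $T=o(\ell)$ and $\mu^*=M$. Suppose that each block $z$ has a local event of probability at least $1-p_0$, on which we call $z$ \emph{good}, and that each good block carries a connected graph $\cG_z$ such that:
\begin{enumerate}[$(\mathrm i)$]
\item $\cG_z$ has at most $K$ vertices, they are hubs in $Q_z$, and adjacent vertices are coupled;
\item distinct vertices of $\bigcup_z\cG_z$ are at least $10R$ apart;
\item the graphs of good nearest-neighbor blocks have a common vertex.
\end{enumerate}
Then, for small $g$, the gas is condensed for $\mu_*\le\mu\le\mu^*$.
\end{proposition}

\begin{proof}
Fix $\omega$. We use only good blocks whose cube of side $9b$ lies in $\Lambda$, and from now on ``hub'' and ``edge'' refer to their graphs. For a directed edge $e=(u,v)$, let $\mathcal S_e$ be the family of chains that couples $u$ to $v$, and let $\bar e=(v,u)$. Put $B_v^j=B_{R+j\sqrt R}(v)$ for $j=1,2,3$. A \emph{candidate} at $v$ is a leg in $B_v^2$ with both endpoints in $B_v^1$.

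\smallskip\noindent\textbf{Step 1: Particle numbers.} Let $\bar N_I$ be the time average of the number of particles in the unit cube $I$. Under the first alternative let $\delta>0$ be a small constant, depending on $\eps$ and $K$, and use Lemma~\ref{LemAverage}(ii) with a large fixed $s$. Under the second let $\delta$ be a large constant and use Lemma~\ref{LemAverage}(i). In both cases $\delta T/\ell$ is as small as we wish, and
\[
 \mathbf P(\bar N_I>\delta/g\text{ for all }I\in A)\le e^{-c|A|/g}
\]
for every family $A$ of unit cubes at mutual distance at least $b$.

Now let $A$ be a set of hubs. Let $\chi_v$ be $1$-Lipschitz, equal to one on $B_{R+r_w}(v)$ and zero outside $B_{R+r_w+1}(v)$. For $f=-c\eta\sum_{v\in A}\chi_v^2$ with small $c$ we have $f/\beta+|\nabla f|^2/4\le f/(2\beta)$. We apply Lemmas~\ref{LemFixed} and~\ref{LemAverage}(iii). For some $c_4>0$, the probability that fewer than $2c_4\eta/g$ legs start in each ball $B_{R+r_w+1}(v)$, $v\in A$, is at most $e^{-c\eta^2|A|/g}$.

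Let $n'$ be the total number of legs that start in these balls and have diameter above $\sqrt R/2$. Turning an arbitrary subset of them into jumps, Lemma~\ref{LemJump} gives
\[
 \ln\langle2^{n'}\rangle\le CR^de^{-cR}|A|/g=o(\eta)|A|/g\ .
\]
All other legs that start in these balls are candidates. So the probability that every hub in $A$ has fewer than $c_4\eta/g$ candidates is at most $2e^{-c\eta^2|A|/g}$.

A block contains only $b^d$ unit cubes, and $\eta\ge\ell^{-5d}$. Hence the blocks that contain a cube with $\bar N_I>\delta/g$, or a hub with fewer than $c_4\eta/g$ candidates, form an $o(1)$-sparse set under $\mathbf P$. We call these blocks \emph{exceptional}.

\smallskip\noindent\textbf{Step 2: Switches and strands.} We add auxiliary randomness, which leaves all total weights unchanged. The same rules are used in configurations with an open chain.

The mass $p_v(x,y)$ of the candidates from $x$ to $y$ satisfies $g^\eps\le e^{-CR^2-\beta\ell_1}\le p_v\le C$ on $B_v^1\times B_v^1$. \emph{Mark} each candidate independently with probability $g^{2\eps}/p_v(x,y)$. If $X$ is marked at $v$ and $Y$ is any other leg, put
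\[
 \bar U(X,Y)=g\|w\|_\infty\int_0^\beta1_{B_v^3}(Y_t)\,dt\ \ge\ U(X,Y)\ .
\]
This definition is symmetric when both legs are marked. For two unmarked legs put $\bar U=U$. \emph{Link} each pair of legs independently with probability $1-e^{U-\bar U}$. An unlinked pair then has the weight $e^{-\bar U}$.

A \emph{switch} is a marked leg without links. Its interaction with the other legs depends neither on its path nor on its endpoints. We integrate out its path. Apart from that interaction, it then has the constant weight $g^{2\eps}$.

Removing the switches cuts the cycles that contain them into \emph{strands}. A strand is a chain, possibly reduced to one point. It is \emph{free of type} $e$ if it belongs to $\mathcal S_e$ and has no marked or linked leg. The \emph{background} $\xi$ consists of all other strands and all cycles without switches, together with their marks and links.

At each hub $v$ the switches form an arbitrary matching between the ends and the starting points of strands in $B_v^1$. Given $\xi$, the weight of having $n_e$ free strands $\sigma_{e,1},\dots,\sigma_{e,n_e}$ of each type is therefore proportional to
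\begin{equation}\label{Weight}
 \prod_e\frac1{n_e!}\prod_{i\le n_e}\Pi_e(d\sigma_{e,i})\ \prod_vm_v!\,\kappa_v^{m_v}\ e^{-U_{\rm free}}\ .
\end{equation}
It is subject to the constraint that the number of ends and the number of starting points at $v$ agree; their common value is the number $m_v$ of switches. The other symbols have the following meaning.
\begin{itemize}
\item $\kappa_v$ is $g^{2\eps}$ times the Boltzmann factor between one switch at $v$ and $\xi$.
\item $\Pi_e$ is the chain measure on $\mathcal S_e$, multiplied by the probability that no leg is marked and by the Boltzmann factors of the chain with itself and with $\xi$. Its mass is denoted by $|\Pi_e|$.
\item $U_{\rm free}$ is the sum of the pair interactions among free strands and switches. Each pair contributes at most $CgT^2$, and pairs more than a bounded number of blocks apart contribute nothing.
\end{itemize}
Write $m_v!=\int_0^\infty s_v^{m_v}e^{-s_v}ds_v$. This introduces variables $s_v$ which, given everything so far, are independent and Gamma distributed with parameter $m_v+1$. For $e=(u,v)$ put
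\[
 \lambda_e=|\Pi_e|\sqrt{s_u\kappa_us_v\kappa_v}\ .
\]

Consider a hub $v$ with no exceptional block nearby. It has between $c_4\eta/g$ and $CR^d/g$ candidates. Each is marked with a probability between $cg^{2\eps}$ and $g^\eps$. A marked leg has no link with probability at least $e^{-CR^d}=g^{o(1)}$. For two marked legs, the probability that neither has a link is at most $e^{Cg}$ times the product of the two probabilities. Also $\kappa_v\ge g^{2\eps}e^{-CR^d}$. By Chebyshev's inequality, with conditional probability $1-o(1)$ given the legs,
\begin{equation}\label{Typical}
 \text{at most $g^{-1+\eps/2}$ legs are marked at $v$,}\qquad m_v\ge g^{-1+4\eps}\ ,\qquad s_v\kappa_v\ge g^{-1+8\eps}\ .
\end{equation}
Given the legs, these events are independent for different hubs.

Suppose that no exceptional block is near the edge $e$ and that \eqref{Typical} holds at all hubs near $e$. A chain in $\mathcal S_e$ has interaction at most $C\delta T\le\eps\ell/2$ with the unmarked legs of $\xi$. Its interaction with the marked legs and with itself is $o(1)$. It is unmarked with probability at least $(1-g^\eps)^T=1-o(1)$. Hence $|\Pi_e|\ge g^{1-9\eps}$, and
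\begin{equation}\label{Large}
 \lambda_e\ge g^{-\eps}\ .
\end{equation}

\smallskip\noindent\textbf{Step 3: An integer current.} We realize the free strands of type $e$ as the first $n_e$ terms of an infinite sequence of independent samples from $\Pi_e/|\Pi_e|$. Condition on $\xi$, on the $s_v$ and on these sequences. Distribute $(s_v\kappa_v)^{m_v}$ evenly over the ends and starting points at $v$. Then \eqref{Weight} becomes
\[
 \prod_e\frac{\lambda_e^{n_e}}{n_e!}\ e^{-U_{\rm free}(n)}\ .
\]
To define $U_{\rm free}$ for all $n$, we let $m_v(n)$ be the larger of the number of ends and the number of starting points at $v$. The constraint prescribes the divergence of the current $k_e=n_e-n_{\bar e}$.

Fix an orientation of each edge and let
\[
 S_e(k)=\sum_{n-\bar n=k}\frac{\lambda_e^n\lambda_{\bar e}^{\bar n}}{n!\,\bar n!}\ ,\qquad k\in\Z\ .
\]
The normalized terms of this sum define a law of $(n,\bar n)$, with expectation $\mathrm E_k$. The likelihood ratio between $k+1$ and $k$ is proportional to $(n-k)_+$, so $n$ is stochastically increasing in $k$. In the same way $\bar n$ is stochastically decreasing. We realize all these laws by the quantile transform of one uniform variable for each edge, and we condition on these variables too. Then $n_e$ and $n_{\bar e}$ are $1$-Lipschitz functions of $k_e$, and the current has the weight
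\begin{equation}\label{Current}
 F(k)=\prod_eS_e(k_e)\ e^{-U_{\rm free}(n(k))}\ .
\end{equation}

We have $\mathrm E_kn=\lambda_eS_e(k-1)/S_e(k)$ and $\mathrm E_k\bar n=\lambda_{\bar e}S_e(k+1)/S_e(k)$. Therefore
\[
 \frac{S_e(k)^2}{S_e(k-1)S_e(k+1)}=\frac{\mathrm E_{k+1}n}{\mathrm E_kn}\ ,\qquad0\le\mathrm E_{k+1}n-\mathrm E_kn\le1\ ,\qquad\mathrm E_{k+1}n\cdot\mathrm E_k\bar n=\lambda_e\lambda_{\bar e}\ .
\]
For $k\ge0$ the last identity gives $\mathrm E_{k+1}n\ge\sqrt{\lambda_e\lambda_{\bar e}}$, and the case $k\le0$ is symmetric. So, if \eqref{Large} holds for $e$ and $\bar e$, all second differences of $\ln S_e$ on $\Z$ are bounded by $2g^\eps$.

Now let $u\ne v$ be hubs, $x\in B_u^1$ and $y\in B_v^1$. In $Z\gamma(x,y)$ keep only the configurations whose open chain begins and ends with a switch. Then $x$ acts as an additional end at $u$, and $y$ as an additional starting point at $v$. We obtain the same weight \eqref{Current}, multiplied by $\sqrt{s_u\kappa_us_v\kappa_v}$. The only other change is that $\delta_u-\delta_v$ is added to the prescribed divergence.

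\smallskip\noindent\textbf{Step 4: Gaussian weights.} Assign each $S_e$, and each pair term of $U_{\rm free}$ according to the types involved, to a nearby good block. This writes $F=\prod_zF_z$. The factor $F_z>0$ depends on $k$ only on a set $\mathcal E_z$ of boundedly many edges near $z$. We include the edges of $\cG_z$ in $\mathcal E_z$. Put $\zeta=g^{\eps/4}$. Call $a\in\Z^{\mathcal E_z}$ \emph{regular} if there is a vector $b_a$ such that
\begin{equation}\label{Regular}
 \big|\ln F_z(a+j)-\ln F_z(a)-b_a\cdot j\big|\le\zeta|j|^2\qquad\text{for all }j\in\Z^{\mathcal E_z}\ ,
\end{equation}
and fix one such vector for each regular $a$.

Independently for each $z$, sample $j\in\Z^{\mathcal E_z}$ with probability proportional to $e^{-|j|^2/\ell^2}$, and put $a=k|_{\mathcal E_z}-j$. If $a$ is regular and $s_v\kappa_v\ge1$ on $\cG_z$, we \emph{accept} $z$ with probability
\[
 \frac{F_z(a)\,e^{b_a\cdot j-\zeta|j|^2}}{F_z(k)}\in\big[e^{-2\zeta|j|^2},1\big]\ .
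\]
In all other cases we \emph{reject} $z$. We condition on which blocks are accepted, on $a$ for each accepted block, and on $k|_{\mathcal E_z}$ for each rejected block. The edges in $\mathcal E_z$ for a rejected block are called \emph{frozen}.

For an accepted block, $F_z(k)$ is now replaced by a constant times
\[
 \exp\big(b_a\cdot(k-a)-(\ell^{-2}+\zeta)|k-a|^2\big)\ .
\]
For a rejected block it is replaced by a constant. So the current on the unfrozen edges has the exact weight
\begin{equation}\label{Gauss}
 \Gamma(k)=\exp\Big(-\sum_eq_ek_e^2+\text{linear terms}\Big)\ ,\qquad0<q_e\le C\ell^{-2}\ .
\end{equation}

Suppose that \eqref{Typical} and \eqref{Large} hold near $z$ and that the sampled vector has length at most $\ell^2$. At the point $a$, at most $Cg^{-1+\eps/2}$ free strands and switches enter $F_z$. Changing $a$ by $j$ adds or removes at most $C|j|$ of them. So the pair terms change by at most
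\[
 CgT^2\big(g^{-1+\eps/2}+|j|\big)|j|\le\tfrac12\zeta|j|^2\ .
\]
Together with the bound on the second differences of $\ln S_e$, this proves \eqref{Regular}. Such a block is thus accepted with conditional probability $1-o(1)$.

Combining this with Steps 1 and 2, we conclude that the good blocks whose graph has a frozen edge, together with the rejected ones, form a $p$-sparse set. Here $p=o(1)$ uniformly in $\omega$, $L$ and $\mu$. Let $\cB$ be the union of this set with the set of blocks in $\Lambda$ that are not good.

\smallskip\noindent\textbf{Step 5: The second moment.} Let $z_1,z_2$ be blocks with $|z_1-z_2|_\infty>3$, both at distance at most $cL$ from the origin. Suppose that
\begin{equation}\label{Connected}
 \sum_{A\subset\cB}c_{z_1z_2}(A)<1\ .
\end{equation}
Let $u\in\cG_{z_1}$ and $v\in\cG_{z_2}$ be hubs chosen in advance. By (i) and (iii), each block path from Lemma~\ref{LemPaths} supports a self-avoiding path of unfrozen edges from $u$ to $v$. We regard it as a unit flow $\pi$. By \eqref{Gauss} and Lemma~\ref{LemPaths}(ii), two independent copies satisfy $\mathrm E\exp(2\sum_eq_e\pi_e\pi_e')\le3$ for small $g$.

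Let $Y_0$ be the sum of $\Gamma$ over the currents with the prescribed divergence. Let $Y_\pm$ be the sums with $\pm(\delta_u-\delta_v)$ added to the divergence. For Gaussian weights,
\[
 \frac{\Gamma(k-\pi)\Gamma(k-\pi')}{\Gamma(k)}=\Gamma(k-\pi-\pi')\,e^{2\sum_eq_e\pi_e\pi'_e}\ .
\]
Summing over the currents $k$ counted by $Y_+$, the Cauchy--Schwarz inequality gives
\[
 Y_0^2=\Big(\sum_k\mathrm E\,\Gamma(k-\pi)\Big)^2\le Y_+\sum_k\frac{\mathrm E[\Gamma(k-\pi)\Gamma(k-\pi')]}{\Gamma(k)}\le3Y_+Y_-\ .
\]
Hence $Y_++Y_-\ge Y_0$. Integrate this over everything we have conditioned on. Since $\gamma(x,y)=\gamma(y,x)$, the last paragraph of Step 3 yields
\begin{equation}\label{Lower}
 \gamma(x,y)\ge\tfrac12\,\mathbf P\big(\eqref{Connected}\text{ holds}\big)\qquad\text{for }x\in B_u^1,\ y\in B_v^1\ .
\end{equation}

It remains to treat the dependence on $\omega$. Let $\cB_0\subset\Z^d$ be the set of all blocks that are not good. By Step 4, the $\mathbf P$-expectation of the sum in \eqref{Connected} is at most
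\[
 \Theta_{z_1z_2}(\omega)=\sum_Ac_{z_1z_2}(A)\,p^{|A\setminus\cB_0|}\ ,
\]
which depends neither on $L$ nor on $\mu$. The $\PP$-expectation of $p^{|A\setminus\cB_0|}$ is at most $p_1^{|A|}$ if $p_0$ and $g$ are small.

Consider all pairs of distinct blocks in a centered cube of $n^d$ blocks. Split $\Theta$ into the terms with $A$ within distance $\sqrt n$ of $\{z_1,z_2\}$ and the remaining terms. Truncate the first part at one. Its average over the pairs has mean at most $1/100$ and, by locality, variance at most $Cn^{-d/2}$. The average of the second part has mean at most $Cn^{-1/16}$, by Lemma~\ref{LemPaths}(i).

Apply the Borel--Cantelli lemma along $n=2^j$. Almost surely, for all large $j$, at least half of the pairs have $\Theta\le1/2$. Both blocks of such a pair are good, and the right side of \eqref{Lower} is at least $1/4$. Choose $2^j$ comparable to $L/b$. Since $\gamma$ has a non-negative kernel, we obtain $\langle1_\Lambda,\gamma1_\Lambda\rangle\ge c(L/b)^{2d}$.
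\end{proof}

\section{Main results I: The critical density}\label{SecMainI}

\noindent We can now compare the two criteria. For the first theorem it is enough to use empty balls as hubs.

\begin{theorem}[Critical density]\label{ThmDensity}
Let $d\ge3$ and $0<\beta<\infty$. There is $\nu_0(d,r)>0$ with the following property. For all $\eps,M>0$ there is $g_0>0$ such that, for each fixed $0<g<g_0$:
\begin{enumerate}[$(\mathrm i)$]
\item For soft or hard obstacles, the gas is localized at the densities
\[
 0<\rho\le\frac1{g\,|\ln g|^{d+\eps}}\ .
\]
\item For soft obstacles, and for hard obstacles with $\nu<\nu_0$, the gas is condensed at the densities
\[
 \frac1{g\,|\ln g|^{d-\eps}}\le\rho\le\frac Mg\ .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
\textbf{Part I:} \emph{For fixed $\theta>1$ and small $g$, the gas is localized for $\mu\le\mu_\theta$.}

Let $b=\ell^{\theta'}$ with $1<\theta'<\min\{\theta,2\}$. By \eqref{Lifshitz}, there is $\kappa>0$ such that $E(Q_z)\ge(1+\kappa)\mu_\theta$ with high probability. In that case Lemma~\ref{LemOne}(iii) shows that $z$ is insulating with $O=Q_z$ and $a=b/2$, since $\sqrt{\mu_\theta}\,b/\ell\to\infty$. Apply Proposition~\ref{PropAbs}.

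\smallskip\noindent\textbf{Part II:} \emph{For fixed $\theta<1$, fixed $M'$ and small $g$, the gas is condensed for $\mu_\theta\le\mu\le M'$, under the assumptions of} (ii).

Choose $\max\{\theta,1/2\}<\theta_1<\theta_2<1$, let $b=\ell^{\theta_2}$, and define $R$ by $\lambda_dR^{-2}=\mu_{\theta_1}$. If $V=0$ on $B_{R+3\sqrt R}(v)$, then $v$ is a hub for $\mu_*=\mu_\theta$. This event has probability $\ell^{-d\theta_1+o(1)}$. For soft obstacles, call such a point \emph{suitable}.

For hard obstacles, the closed unit cubes that meet an obstacle form a $p$-sparse set, where $p$ is small if $\nu<\nu_0$. Here we require in addition that a suitable point is not enclosed by a $*$-connected set of at most $\ell_1^2$ such cubes. Both requirements are decreasing in the Poisson process, and the second has probability at least $1/2$. By the Harris inequality, a point is again suitable with probability $\ell^{-d\theta_1+o(1)}$.

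Suitability is independent for the points of $\ell_1^3\Z^d$, and a block contains $\ell^{d\theta_2-o(1)}$ of these points. So with high probability $z$ and its nearest neighbors each contain a suitable one. Let $v_z$ be the lexicographically first in the block $z$, and let $\cG_z$ be the star that joins $v_z$ to the corresponding points of the neighbors.

For hard obstacles, with high probability all clusters of obstructed cubes near $Q_z$ have at most $\ell_1^2$ elements. By rerouting, neighboring hubs are then joined by a path of at most $Cb\ell_1^2$ obstacle-free unit cubes. For soft obstacles take a shortest path of cubes, on which $V\le\ell_1$ with high probability. In both cases, the chains that follow this path at one cube per leg have size at most $T=Cb\ell_1^2=o(\ell)$ and mass at least $e^{-Cb\ell_1^2}=g^{o(1)}$. Apply Proposition~\ref{PropEx} with its second alternative.

\smallskip\noindent\textbf{Part III:} \emph{For fixed $\theta>0$, almost surely, all limit points of $g\rho_L(\mu_\theta)$ as $L\to\infty$ are $\ell^{-d\theta+o(1)}$.}

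For the lower bound let $\theta'>\theta$ and $\lambda_dR^{-2}=\mu_{\theta'}$. The empty balls of radius $R$ centered on $10R\Z^d$ have density $\ell^{-d\theta'+o(1)}$. By Lemma~\ref{LemAverage}(iii), each of them accounts for at least $c(\mu_\theta-\mu_{\theta'})/g$ particles. Now let $\theta'\downarrow\theta$.

For the upper bound let $\theta'<\theta$, $\mu=\mu_\theta$, $\cD=\cD_{\theta'}\cap\Lambda$ and $F=\Lambda\setminus\cD$. Put $P=e^{-\beta(h_\Lambda-\mu)}$ and $P_F=1_FP1_F$. By Lemma~\ref{LemOne} and the ergodic theorem,
\[
 \|P_F\|\le1-c\mu\ ,\qquad\limsup_{L\to\infty}|\cD|/|\Lambda|\le\ell^{-d\theta'+o(1)}\ .
\]
By Lemma~\ref{LemAverage}(i), each unit cube of $\cD$ contains at most $C/g$ points on average. Cycles with no point in $\cD$ contain on average at most $\sum_{k\ge1}\tr P_F^k\le C|\Lambda|/\mu$ points.

Every other point in $F$ lies on a unique excursion from $\cD$ to $\cD$. Weighted with the number of their points in $F$, these excursions have the kernel
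\[
 t=\sum_{k\ge1}k\,1_\cD P1_FP_F^{k-1}1_FP1_\cD\ ,\qquad\|t\|\le C\mu^{-2}\ ,\quad\tr t\le C\mu^{-2}|\cD|\ .
\]
An excursion is either a whole cycle, or it leaves an open chain when it is removed. So these points number on average at most $\tr t+\tr(t\gamma)\le C\mu^{-2}(|\cD|+\tr1_\cD\gamma)$. Since $\mu^{-2}=\ell^{o(1)}$, the upper bound follows on letting $\theta'\uparrow\theta$.

\smallskip\noindent\textbf{Conclusion.} We may assume $\eps<1$. By Part III and the monotonicity of $\rho_L$, the densities in (i) correspond for large $L$ to $\mu\le\mu_\theta$ with $\theta=1+\eps/(2d)$. Those in (ii) correspond to $\mu\ge\mu_\theta$ with $\theta=1-\eps/(2d)$. Lemma~\ref{LemAverage}(iii), whose constant depends only on $\beta$ and $w$, can also be applied to empty balls of radius $r_w$. It gives $\liminf_Lg\rho_L(\mu)\ge c(\mu-\lambda_dr_w^{-2})$. So $\rho\le M/g$ forces $\mu\le M'$ for a constant $M'$. Parts I and II complete the proof.
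\end{proof}

\section{Main results II: The exact location of the transition}\label{SecMainII}

\noindent The last proof shows that the critical chemical potential is $(1+o(1))c_0(\ln\ell)^{-2/d}$. The density of occupied clearings varies by unbounded factors within this window, so we need a finer parameter. For soft obstacles define
\[
 n_g(\mu)=-\ln\PP\big(E(\Lambda_{|\ln g|/\alpha})>\mu\big)\ .
\]
This non-decreasing function depends only on the one-particle operator. Lemma~\ref{LemIslands} will show that it is asymptotically the mean number of clearings with energy below $\mu$ in a cube of side $\ell/\alpha$.

\begin{theorem}[Exact threshold]\label{ThmExact}
Let $d\ge3$ and $0<\beta<\infty$, and let the obstacles be soft, with arbitrary $\nu,r,V_0$. For all $0<\eps_0<n_c$ and $M>0$ there is $g_0>0$ such that, for each fixed $0<g<g_0$:
\begin{enumerate}[$(\mathrm i)$]
\item the gas is localized on $\{\mu:n_g(\mu)\le n_c-\eps_0\}$;
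\item the gas is condensed on $\{\mu\le M:n_g(\mu)\ge n_c+\eps_0\}$.
\end{enumerate}
\end{theorem}

We need two lemmas. Fix $n>0$, and in both lemmas let
\[
 \mu=\mu(n):=\inf\{\mu':n_g(\mu')\ge n\}\ ,\qquad\eta_0=\ell^{-2d}\ .
\]
By \eqref{Lifshitz}, $\mu=(1+o(1))\mu_1$. The first lemma uses a dilation of the obstacles, a device employed in \cite{Szn23}.

\begin{lemma}\label{LemIslands}
There are a radius $R\in[\ell^{1/(10d)},2\ell^{1/(10d)}]$ and a stationary random set of \emph{islands} in $\Z^d$, membership in which is determined by the Poisson points within distance $2R$, with the following properties.
\begin{enumerate}[$(\mathrm i)$]
\item Rescaled by $\alpha/\ell$, the islands converge in law to a Poisson process of intensity $n$.
\item Let $Q$ be an open cube of side $A\ell$, with $A$ fixed. With high probability, the islands within distance $\ell$ of $Q$ are at least $10R$ apart, they satisfy $E(B_R(v))\le\mu-\eta_0$, and
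\[
 E(O)\ge\mu+\eta_0/2\qquad\text{for }O=Q\setminus\bigcup_{v\text{ island}}\overline{B_R(v)}\ .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We first choose $R$ such that
\begin{equation}\label{Wegner}
 \PP\big(\mu-\eta_0<E(B_R(0))\le\mu+\eta_0\big)=o(\ell^{-d})\ .
\end{equation}
Let $R_0=\ell^{1/(10d)}$, $s=8\eta_0R_0^2/\lambda_d$ and $F_R(t)=\PP(E(B_R(0))\le t)$. The function $F_R(\mu-\eta_0)$ increases with $R$ and is at most one. So some $R\in[R_0,2R_0]$ satisfies $F_{(1+s)R}(\mu-\eta_0)\le F_R(\mu-\eta_0)+Cs$.

Dilate the Poisson points, the ball $B_R(0)$ and its ground state by the factor $1+s$, keeping $r$ fixed. The potential energy does not increase, and the kinetic energy drops by at least $s\lambda_dR^{-2}\ge2\eta_0$. On the relevant region, the law of the points changes by at most $CsR^d$ in total variation. Hence
\[
 F_R(\mu+\eta_0)\le F_{(1+s)R}(\mu-\eta_0)+CsR^d\le F_R(\mu-\eta_0)+CsR^d\ ,
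\]
which proves \eqref{Wegner}.

In this proof ``deep'' means $\theta$-deep with $\theta=1-1/(8d)$. Then $\mu_\theta\ge(1+c)\mu$, and a point is deep with probability at most $\ell^{-d+1/4}$. A \emph{well} is a deep point that is lexicographically first among the deep points within distance $3\ell_1$. An \emph{island} is a well $v$ with $E(B_R(v))\le\mu$.

Near $Q$, the expected number of pairs of deep points at a distance in $(3\ell_1,\ell^{1/4}]$ is at most
\begin{equation}\label{Pairs}
 C\ell^d\,\ell^{d/4}\,\ell^{-2d+1/2}=o(1)\ .
\end{equation}
So with high probability the wells near $Q$ are more than $\ell^{1/4}$ apart, and each deep point is within $3\ell_1$ of a well. By \eqref{Wegner} we may also assume that no well near $Q$ has $E(B_R(v))\in(\mu-\eta_0,\mu+\eta_0]$.

Suppose that $E(O)<\mu+\eta_0/2$, and let $\psi$ be a normalized ground state of $h_O$. By Lemma~\ref{LemOne}(ii), $h_O-E(O)\ge c\mu$ on functions supported at distance more than $4\ell_1$ from the wells. Agmon's estimate then shows that $\psi$ has $L^2$-norm at most $C\mu^{-1}e^{-c\sqrt\mu R}=o(\eta_0)$ outside the balls $B_{R/2}(v)$ around the wells. Let $\chi_v$ be a cutoff supported in $B_R(v)$ and equal to one on $B_{R/2}(v)$. Then
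\[
 \sum_{v\text{ well}}\big\langle\chi_v\psi,(h-E(O))\chi_v\psi\big\rangle=\sum_{v\text{ well}}\|\psi\nabla\chi_v\|_2^2=o(\eta_0)\ .
\]
But $\chi_v\psi=0$ if $v$ is an island, and $E(B_R(v))>\mu+\eta_0$ for the other wells. So the left side is at least $\eta_0/4$. This contradiction proves (ii).

For (i) we use the Poisson process approximation of \cite[Theorem~2]{AGG89}. For indicators with finite-range dependence, it bounds the total variation distance from a Poisson process with the same means by a constant times a sum over pairs within the range. The sum involves the products of the probabilities and, for distinct sites, the joint probabilities. Here it is $o(1)$ by the estimate in \eqref{Pairs}.

It remains to find the intensity. With high probability no deep point lies within $2R$ of the boundary of $Q=\Lambda_{\ell/\alpha}$. By (ii) we then have $E(Q)\le\mu-\eta_0$ if $Q$ contains an island, and $E(Q)\ge\mu+\eta_0/2$ otherwise. So the probability that $Q$ contains no island equals $e^{-n_g(\mu\pm\eta_0/4)}+o(1)$ for both signs. By the definition of $\mu$, it tends to $e^{-n}$.
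\end{proof}

The second lemma says that, away from the islands, tunnelling at the positive energy $\mu$ is no easier than at energy zero. The difficulty is that a path gains weight by lingering in the many clearings whose energy is slightly above $\mu$.

\begin{lemma}\label{LemTunnel}
Let $O$ be as in Lemma~\ref{LemIslands} and let $\eps>0$. With high probability,
\[
 G^O_\mu(x,y)\le e^{-\alpha|x-y|+\eps\ell}\qquad\text{for all }x,y\in O\ .
\]
\end{lemma}

\begin{proof}
Fix a large $K$ and define $\theta$ by $\mu_\theta=3K\mu_1$. Let $F=O\setminus\cD_\theta$. Let $G^\circ_\mu$ be the sum in Lemma~\ref{LemOne}(iii), that is, the mass of the chains in $O$ whose intermediate points lie in $F$. By parts (ii) and (iii) of that lemma,
\[
 G^\circ_{K\mu}(x,y)\le C\mu^{-1}e^{-c\sqrt\mu|x-y|}\ .
\]
We may assume that $V\le\ell_1$ near $Q$. The strong Markov property at $\tau_y$ and $d\ge3$ give $G^\circ_0(x,y)\le Cq_0(x,y)\le\ell^Ce^{-D_0(x,y)}$. H\"older's inequality in the number of legs yields
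\begin{equation}\label{Holder}
 G^\circ_\mu(x,y)\le G^\circ_{K\mu}(x,y)^{1/K}G^\circ_0(x,y)^{1-1/K}\le\ell^Ce^{-(1-1/K)D_0(x,y)-c\sqrt\mu|x-y|}\ .
\end{equation}

Decompose a general chain as follows. Follow it until an intermediate point lies in a tile of $\cD_\theta$, go on to the last intermediate point in that tile, and repeat. This gives
\[
 G^O_\mu\le\sum_{m\ge0}\ \sum_{T_1,\dots,T_m}G^\circ_\mu\prod_{i=1}^m\Big(1_{T_i}(1+G^O_\mu)1_{T_i}G^\circ_\mu\Big)\ ,
\]
where the $T_i$ are distinct tiles of $\cD_\theta$ that meet $Q$. By Lemma~\ref{LemIslands}(ii), the kernel of $G^O_\mu$ is at most $C/\eta_0$. Two points of one tile satisfy $D_0\le C\ell_1^2$, as one sees by following a straight tube.

By Lemma~\ref{LemOne}(i) and independence, there is a constant $k_0$ such that, with high probability, no ball of radius $\ell^{\theta/4}$ near $Q$ meets $k_0$ tiles of $\cD_\theta$. Indeed, the probability of the contrary is at most $C\ell^d(\ell^{d\theta/4}\ell^{-d\theta/2})^{ck_0}$. So the steps between any $k_0$ consecutive tiles $T_i$ have total length at least $\ell^{\theta/4}/2$.

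Now insert \eqref{Holder} and use the triangle inequality for $D_0$. There are at most $C\ell^d$ choices for each tile, so
\[
 G^O_\mu(x,y)\le e^{-(1-1/K)D_0(x,y)}\sum_{m\ge0}\exp\Big(C(m+1)\ell_1^2-c\sqrt\mu\,\ell^{\theta/4}\lfloor m/k_0\rfloor\Big)\ .
\]
The last sum is $e^{o(\ell)}$. The claim follows from \eqref{Shape} if $K$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmExact}]
(i) Let $n=n_c-\eps_0/2$ and $\mu_*=\mu(n)$. All chemical potentials in (i) are at most $\mu_*$. Choose $\eps>0$ with $n(1+3\eps)^d<n_c$, and join two islands if their distance is at most $(1+3\eps)\ell/\alpha$. Let $b=A\ell$, where $A$ is a large constant. By (P1) and Lemma~\ref{LemIslands}(i), with probability at least $1-p_0/2$ the islands in the cube of side $4b$ around the block $z$ have no component of diameter $b/2$ or more.

Let $O$ be $Q_z$ with the closed balls around the islands removed, and let $a=(1+2\eps)\ell/\alpha$. Suppose that some path between the block and $\partial Q_z$ violates condition (a) of Section~\ref{SecAbs}. Then the islands whose balls it visits consecutively are at most $a+2\ell^{2/3}+2R\le(1+3\eps)\ell/\alpha$ apart. The first and the last of them are equally close to the ends of the path. For large $A$ they form a connected set of diameter at least $b/2$, which we have excluded.

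By Lemma~\ref{LemTunnel}, condition (b) holds with high probability. So $z$ is insulating with probability at least $1-p_0$, and Proposition~\ref{PropAbs} applies.

(ii) Let $n=n_c+\eps_0$ and $\mu_*=\mu(n)$. All chemical potentials in (ii) are at least $\mu_*$. By Part II of the proof of Theorem~\ref{ThmDensity}, it suffices to treat $\mu\le\mu^*:=\mu_{1/2}$. Choose $0<\eps<1/20$ with $n(1-12\eps)^d>n_c$, and join two islands if their distance is at most $(1-12\eps)\ell/\alpha$. Let $b=A\ell$. By Lemma~\ref{LemIslands}(ii) and $\eta_0\ge R^{-20d^2}$, with high probability the islands near $Q_z$ are hubs and are at least $10R$ apart.

We claim that joined islands $u,v\in Q_z$ are coupled. Fix $s>0$ with $\alpha_s\le(1+\eps/2)\alpha$. By \eqref{Shape}, with high probability
\[
 q_s(x,v)\ge g^{1-11\eps}
\]
for all such pairs and all $x\in B_1(u)$. Paths with $\tau_v>\ell/s$ contribute at most $g$ to $q_s$. The number of unit cubes that Brownian motion visits in time $\beta$ has an exponential moment, uniformly in the starting point. So the paths whose first $\lceil\ell/(s\beta)\rceil+1$ legs have size above $T=C(s)\ell$ also contribute at most $g$.

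For the remaining paths drop the factor $e^{-s\tau_v}$, and keep the path in $B_2(v)$ from $\tau_v$ until the next multiple of $\beta$. This costs a factor $ce^{-\beta\ell_1}$. The resulting chains have size at most $T$ and mass at least $g^{1-10\eps}$. They stay within distance $b$ of $Q_z$ if $A$ is large compared with $C(s)$. This proves the claim.

Now choose $A$ large and then $K$ large. By (P2) and Lemma~\ref{LemIslands}(i), with probability at least $1-p_0/2$ the cube $Q_z$ contains at most $K$ islands, and their graph has exactly one large component $\cG_z$, which comes within $\ell/\alpha$ of every face. Call $z$ good if this holds and if the islands in $Q_z$ are hubs, are at least $10R$ from every other island, and are coupled whenever they are joined. This is a local event of probability at least $1-p_0$.

If $z$ and $z'$ are good neighbors, then $\cG_z$ contains a path of diameter at least $b$ inside $Q_z\cap Q_{z'}$. By uniqueness this path belongs to $\cG_{z'}$. Proposition~\ref{PropEx}, with its first alternative, completes the proof.
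\end{proof}

\section{Final remarks}\label{SecFinal}

\noindent Theorem~\ref{ThmDensity} answers, at positive temperature and for a small fixed coupling, the question raised in \cite{BKPS26}. A macroscopically occupied state exists above the critical density and does not exist below it. Such a state is necessarily extended. Indeed, by Lemma~\ref{LemAverage}(i), a state supported on $m$ unit cubes contains at most $Cm/g$ particles.

The critical density is discontinuous at $g=0$. It is finite for the ideal gas, yet it tends to infinity as $g\downarrow0$. Fix any density above the critical density of the ideal gas. Then the gas condenses at $g=0$, while it is localized for every sufficiently small $g>0$. The threshold in Theorem~\ref{ThmExact} depends neither on $\beta$ nor on the shape of $w$. Both enter the tunnelling energy only through factors $g^{o(1)}$.

Several questions remain open here. We do not prove that condensation is monotone in the density, so ``critical density'' refers to the window between our two bounds. The lower bound on the condensate density is far from optimal. For hard obstacles we obtain the asymptotics of Theorem~\ref{ThmDensity}, but neither the exact threshold nor the whole percolation regime. Finally, $\beta$ is fixed before $g$ is chosen, so the theorems do not cover ground states. At zero temperature the tunnelling energy $g^{-1}e^{-\alpha D}$ competes with a charging energy of order $g$ instead of the temperature. This suggests that Theorem~\ref{ThmExact} then holds with $2|\ln g|$ in place of $|\ln g|$.

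\end{document}
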